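\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}

\begin{document}
\title{Universality of the smooth phase and of its boundary\\ in doubly periodic tilings}
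\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dimer models with arbitrary doubly periodic weights in arbitrary planar domains. We show that their non-Hermitian correlation kernel is bounded by an absolute constant after a diagonal conjugation, and we use this bound in place of an exact formula. We prove that the local statistics converge to the smooth Gibbs measure at every point where the limit shape has the corresponding slope. At generic points of the rough--smooth boundary we prove that the kernel and the height function are described by the Airy line ensemble. The second result rests on a scalar kernel on the spectral curve, which is defined for any domain and whose size is determined, up to a polynomial factor, by planar duality.
\end{abstract}

\section{Introduction and statement of results}

A dimer cover of a graph is a set of edges that covers each vertex exactly once. Let $\Gamma$ be a finite planar bipartite graph with positive edge weights and at least one dimer cover. Let $M$ be a random cover, chosen with probability proportional to the product of its weights. The Kasteleyn matrix $K_\Gamma(w,b)$ is the weighted adjacency matrix between white and black vertices, with real signs given by Kasteleyn's rule. For distinct edges $e_i=(w_i,b_i)$ one has \cite{Ken}
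\begin{equation}\label{det}
\mathbb P(e_1,\dots,e_k\in M)=\det\big[K_\Gamma^{-1}(b_i,w_j)K_\Gamma(w_j,b_j)\big]_{i,j=1}^k .
\end{equation}
We are interested in graphs $\Gamma$ that contain a large piece of a periodic graph $\cG$.

\begin{assumption}\label{ass}
$\cG$ is a connected, locally finite, $\Z^2$-periodic planar bipartite graph with positive periodic weights. Each of its edges belongs to a periodic dimer cover.
\end{assumption}

Enlarging the period if necessary, we fix a periodic Kasteleyn matrix $K$ of $\cG$. We say that $\Gamma$ \emph{agrees with} $\cG$ in a simply connected open set if the two graphs have the same vertices, edges, faces and weights there. We then choose the signs so that $K_\Gamma=K$ in this set. Nothing is assumed about the rest of $\Gamma$.

Periodic weights can produce a \emph{smooth} (or gaseous) phase, in addition to the frozen and rough phases of uniform tilings. Local statistics are expected to depend only on the slope of the limit shape \cite{CKP,KOS}, and the boundary of a smooth region is expected to have Airy fluctuations. For lozenge tilings of a hexagon, Duits and Kuijlaars \cite{DK} wrote the correlation kernel in terms of non-Hermitian matrix orthogonal polynomials. Charlier \cite{Ch2} reduced their Christoffel--Darboux kernel to a scalar kernel on a Riemann surface, with such asymptotic questions in view. Our results can be summarized as follows: \emph{in the smooth phase and at generic points of its boundary, these expectations hold for all periodic weights and all domains.} We also work with a scalar kernel on the spectral curve, but we construct it without any orthogonality.

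\paragraph{Earlier works.} The smooth phase has so far been analysed through exact formulas. These cover the two-periodic Aztec diamond \cite{CJ,DK}, Aztec diamonds with higher periods \cite{BB}, and astroidal domains \cite{BBG}. For particular periodic weightings of the hexagon see \cite{Ch1,vHK}. The Airy behaviour at the rough--smooth boundary of the two-periodic Aztec diamond was found in \cite{CJ} for the kernel and in \cite{BCJ} for the height function, and \cite{CDF} proves convergence of the boundary paths themselves. For uniform lozenge tilings, which have no smooth phase, bulk universality in general domains is proved in \cite{Agg} and edge universality in polygons in \cite{AH}. We know of no earlier result on either of our two questions for general weights and domains.

\paragraph{Height functions.} Fix a periodic cover $M_0$. Assign to each vertex $v$ its cell $x_v\in\Z^2$, in such a way that the edges of $M_0$ stay inside cells. The \emph{flux} of a function $j$ on edges along an oriented dual path is $\sum\pm j_e$, with the sign $+$ when the black vertex is on the left. The height function $h$ is the function on faces whose increments are the fluxes of $1_M-1_{M_0}$. We put $\bar h=\E h$ and extend $\bar h$ to the plane by bilinear interpolation of its values at the translates of one face. It is Lipschitz, with a constant depending only on $\cG$. A periodic fractional cover $j$ has a slope $s$, given by $s^\perp=\sum j_e(x_b-x_w)$. Here the sum is over one period and $s^\perp=(-s_2,s_1)$. These slopes fill a polygon, and we call $s$ \emph{interior} if it is interior to this polygon. We write $D_R(x)$ for the disc of radius $R$ about $x$, and $D_R=D_R(0)$.

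\paragraph{The spectral curve.} For $\lambda\in\mathbb C^2$, let $K(\lambda)$ be the finite matrix by which $K$ acts on functions of the form $(\text{periodic})\times e^{\lambda\cdot x}$, and let $P(\lambda)=\det K(\lambda)$. With averages taken over $\lambda\in B+i[0,2\pi]^2$, put
\[
F(B)=\big\langle\log|P(\lambda)|\big\rangle,\qquad G_B(b,w)=\big\langle K(\lambda)^{-1}(b,w)\,e^{\lambda\cdot(x_b-x_w)}\big\rangle .
\]
Let $\sigma(s)=\sup_B(B\cdot s^\perp-F(B))$. For interior $s$, let $\tau_s$ be the support function of the compact convex set $O_s=\{B:\nabla F(B)=s^\perp\}$. The curve $P=0$ is a Harnack curve, and we use the following consequences \cite{KOS,KO1,Mik}.
\begin{itemize}
\item[(F1)] If $s$ is interior and not an integer point, then $O_s=\{B\}$ with $\nabla\sigma(s)=-B^\perp$. Near $s$, $\sigma$ is analytic with positive definite Hessian. The matrix $G_B$ is a two-sided inverse of $K$, and $|G_B(b,w)|\le Ce^{B\cdot(x_b-x_w)}$ locally uniformly in $s$. Formula \eqref{det} with $G_B$ defines a Gibbs measure $\mu_s$ of slope $s$.
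\item[(F2)] A \emph{smooth phase} is a bounded component $O$ of the complement of $\{\re\lambda:P(\lambda)=0\}$. Then $\overline O=O_s$ for an interior integer point $s$. The kernel $G=G_B$ does not depend on $B\in O$, and it defines a Gibbs measure $\mu$ of slope $s$. The curve $\partial O$ is analytic with non-vanishing curvature. After a change of the signs of $K$, the zeros of $P$ with $\re\lambda\in\partial O$ are real modulo $2\pi i$, and $\nabla P\ne0$ at these zeros.
\end{itemize}
For a smooth phase we write $\tau=\tau_s$. Since $G=G_B$ for all $B\in O$, we have for each $\eta>0$
\begin{equation}\label{Gdecay}
|G(b,w)|\le C_\eta\, e^{-\tau(x_w-x_b)+\eta|x_w-x_b|}.
\end{equation}

\paragraph{Main results.} The first result needs no periodicity.

\begin{theorem}\label{thm:gauge}
For every $\Gamma$ there is a real function $g$ on the vertices such that, for all $b$ and $w$,
\begin{equation}\label{gauge}
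|K_\Gamma(w,b)|\le e^{g(w)-g(b)},\qquad |K_\Gamma^{-1}(b,w)|\le 3\,e^{g(b)-g(w)}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:smooth}
Let $\cG$ satisfy Assumption \ref{ass} and fix a smooth phase, of slope $s$. Suppose that $\Gamma_n$ agrees with $\cG$ in $D_{R_n}$, where $R_n\to\infty$, and that $\osc_{D_{R_n}}(\bar h_n-s\cdot x)=o(R_n)$. Then $K_{\Gamma_n}^{-1}(b,w)\to G(b,w)$ for all $b,w$. In particular, the dimer measures converge locally to $\mu$.
\end{theorem}

Both theorems are proved in Section \ref{sec:smooth}. The hypothesis of Theorem \ref{thm:smooth} allows $o(R_n)$ interfaces to cross the disc, and the theorem says that none of them can be pinned at the origin.

We turn to the boundary of the smooth phase. Let $\Omega$ be a simply connected open set. Suppose that $\Gamma_N$ agrees with $\cG$ in $N\Omega$ and that
\begin{equation}\label{shape}
N^{-1}\bar h_N(Nx)\to h^*(x)\qquad\text{locally uniformly in }\Omega .
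\end{equation}
We call $\{\nabla h^*=s\}$ the \emph{facet}. The next definition is the usual local description of an arctic curve by the complex Burgers equation \cite{KO2}.

\begin{definition}
A point $x_*\in\Omega$ is a \emph{regular} boundary point if there are a real local parametrization $\lambda(p)$ of the spectral curve with $B_*:=\lambda(0)\in\partial O$, and a real analytic function $f$ near $0$, with the following properties. The function $\Phi(p;x)=f(p)+\lambda(p)\cdot x$ satisfies $\Phi(p;x_*)=\Phi(0;x_*)+p^3/3$. For $x$ near $x_*$ consider its two critical points near $0$. If they are real, then $\nabla h^*(x)=s$. If they are non-real, say $p$ and $\bar p$, then $\nabla h^*(x)^\perp=\nabla F(\re\lambda(p))$.
\end{definition}

At a regular point we define linear coordinates $(t,y)$ of a vector $x$ by
\begin{equation}\label{coord}
(\lambda(p)-B_*)\cdot x=yp+tp^2+O(|x||p|^3).
\end{equation}
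Near $x_*$ the facet is $\{y\le t^2+O(t^3)\}$, and its tangent at $x_*$ is the $t$-axis.

\begin{assumption}\label{ass:gen}
The point $x_*$ is regular. On each side of $x_*$, the tangent line runs in the interior of the facet until it crosses the boundary of the facet transversally, at a regular point.
\end{assumption}

The second condition prevents an isolated interface, invisible in the limit shape, from arriving along the tangent line. For a polynomial $r$, put
\begin{equation}\label{Kr}
\cK_r(T,Y;T',Y')=\frac1{(2\pi i)^2}\int du\int dv\;\frac{e^{u^3/3+Tu^2+Yu}}{e^{v^3/3+T'v^2+Y'v}}\,\frac{r(u,v)}{u-v},
\end{equation}
where $u$ runs upwards along the rays $\arg u=\pm\pi/3$, and $v$ along $\arg v=\pm2\pi/3$. The extended Airy kernel
\begin{equation}\label{ext}
\cK^{\rm ext}=\cK_1-1_{T>T'}\,\big(4\pi(T-T')\big)^{-1/2}e^{-(Y-Y')^2/(4(T-T'))}
\end{equation}
is the correlation kernel of the points $T^2-\mathcal A_j(T)$, where $(\mathcal A_j)_{j\ge1}$ is the Airy line ensemble \cite{Joh}.

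Given a centre $x_N$, the \emph{scaled coordinates} $(T,Y)$ of a point $x$ are defined by requiring that $x-x_N$ have coordinates $(N^{2/3}T,N^{1/3}Y)$. Fix a primitive vector $e_1\in\Z^2$ with $y(e_1)>0$. Let $\alpha_T$ be a translate of a fixed simple $e_1$-periodic dual path, passing within bounded lattice distance of the point $(T,0)$. For $\varphi\in C_c^\infty(\R)$, let $H_N(T,\varphi)$ be the flux of $\varphi(Y_e)(1_{e\in M}-\mu(e\in M))$ along $\alpha_T$. This is the integral of $\varphi$ against the increments of the height function, measured relative to the smooth phase.

\begin{theorem}\label{thm:airy}
Under Assumptions \ref{ass} and \ref{ass:gen} there are points $x_N=Nx_*+o(N)$ such that:
\begin{itemize}
\item[(a)] Uniformly for $b,w$ with bounded scaled coordinates $(T,Y)$ and $(T',Y')$,
\[
K_{\Gamma_N}^{-1}(b,w)=G(b,w)-N^{-1/3}e^{B_*\cdot(x_b-x_w)}\big(v_bv_w^*\,\cK_1(T,Y;T',Y')+o(1)\big),
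\]
where $v_bv_w^*$ is the periodic factor \eqref{vv} at $p=0$.
\item[(b)] Jointly for finitely many $(T,\varphi)$, $H_N(T,\varphi)$ converges in distribution to $\mp\sum_j\varphi(T^2-\mathcal A_j(T))$. The sign is $-$ if $(y,t)$ is positively oriented, and $+$ otherwise.
\end{itemize}
\end{theorem}

This theorem is proved in Section \ref{sec:airy}.

\begin{remark}
The centre $x_N$ cannot be read off from the limit shape to the precision $N^{1/3}$, because \eqref{shape} only fixes the domain up to $o(N)$. We obtain no rate of convergence, and we do not treat cusps or the rough--frozen boundary. The regularity of $h^*$ at $x_*$ is a hypothesis.
\end{remark}

\begin{remark}
The matrix inequality behind Theorem \ref{thm:gauge} is due to Rump \cite{Rump}; we include its short proof. Proposition \ref{prop:local} is a local law in the sense of \cite{Agg}. We prove it by the doubling method of Ishii and Lions \cite{IL}, in a reflection form close to \cite{LP}.
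\end{remark}

\section{Applications to tiling models}

\paragraph{Limit shapes.} For simply connected domains whose rescaled boundary heights converge, \eqref{shape} holds by the variational principle \cite{CKP,KOS,Kuc}.

\begin{corollary}\label{cor:shape}
Assume \eqref{shape}. Suppose that $h^*$ is differentiable at $x_0$ and that $\nabla h^*(x_0)$ is the slope of a smooth phase $\mu$. If $z_N\in\Z^2$ and $z_N/N\to x_0$, then the dimer measure seen from $z_N$ converges locally to $\mu$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:smooth} in the disc of radius $\rho_NN$ about $z_N$, where $\rho_N\to0$ slowly enough.
\end{proof}

Suppose that a smooth region is bounded by a closed algebraic curve in $\Omega$, all but finitely many of whose points are regular. See \cite{BB} for Aztec diamonds, and \cite{KO2,ADPZ} for the algebraic structure of such curves in polygons. An algebraic curve has finitely many bitangents, and finitely many tangents through a given point. Hence Assumption \ref{ass:gen} holds at all but finitely many points of the curve.

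\paragraph{The hexagon.} The $r\times q$ periodic lozenge tilings of \cite[Section 2]{Ch2} are dimer covers of the honeycomb lattice with weights $a_{\ell,j}$, $b_{\ell,j}$ and $1$. Assumption \ref{ass} holds for all $r,q$ and all positive weights. Corollary \ref{cor:shape} and Theorem \ref{thm:airy} therefore give the limits of the point process defined by the double contour integral of \cite{DK}, in smooth regions and at generic points of their boundaries. There is no condition on the genus of the spectral curve.

\paragraph{Absence of interface states.} Sheffield's uniqueness theorem \cite{She} concerns translation invariant Gibbs measures. In a smooth phase this restriction can be removed.

\begin{corollary}
Let $\nu$ be a Gibbs measure on $\cG$ under which $h(x)=s\cdot x+o(|x|)$ almost surely, where $s$ is the slope of a smooth phase $\mu$. Then $\nu=\mu$.
\end{corollary}
\begin{proof}
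Given the edges outside $D_{2R}$, $\nu$ is the dimer measure of a graph that agrees with $\cG$ in $D_R$. By dominated convergence, $\E\osc_{D_R}(h-s\cdot x)=o(R)$. So the conditional mean height satisfies the hypothesis of Theorem \ref{thm:smooth} in probability. The conditional probability of each local event thus converges in probability to its $\mu$-probability.
\end{proof}

\section{Proofs of Theorems \ref{thm:gauge} and \ref{thm:smooth}}\label{sec:smooth}

\subsection{Proof of Theorem \ref{thm:gauge}}
Let $L(e,e')$ be the kernel in \eqref{det}, and $A=2L-I$. If $|t_e|<1$ for all $e$, then
\begin{equation}\label{pos}
\det(I+\operatorname{diag}(t)A)=\E\prod_e\big(1+t_e(2\cdot1_{e\in M}-1)\big)>0 .
\end{equation}
This property passes to principal submatrices and to diagonal conjugates of $A$. Let $\Lambda$ be the largest geometric mean of $|A|$ along a cycle of indices. We claim that $\Lambda\le6$.

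Suppose that $\Lambda>6$. After a diagonal conjugation, all entries of $A$ are at most $\Lambda$ in modulus. Restrict $A$ to an extremal cycle $1,\dots,n$, so that $|A_{i,i+1}|=|A_{n,1}|=\Lambda$. Here $n\ge2$, because $|A_{ii}|\le1$. Put $x_i=\pm3^{-i}$, choosing the signs successively so that $A_{i,i+1}x_{i+1}$ has the sign of $\sum_{j\le i}A_{ij}x_j$. Then
\[
|(Ax)_i|\ge\Lambda\Big(3^{-i-1}-\sum_{j\ge i+2}3^{-j}\Big)=\frac\Lambda6|x_i|\quad(i<n),\qquad |(Ax)_n|\ge\Lambda\Big(\frac13-\frac16\Big)\ge\frac\Lambda6|x_n| .
\]
The choice $t_i=-x_i/(Ax)_i$ contradicts \eqref{pos}.

It follows that $|L(e,e')|\le3d_e/d_{e'}$ for some positive numbers $d_e$. Put $e^{g(b)}=\min_{e\ni b}d_e$. Then $|K_\Gamma^{-1}(b,w)K_\Gamma(w,b')|\le3e^{g(b)-g(b')}$. Setting $e^{g(w)}=\max_{b'}|K_\Gamma(w,b')|e^{g(b')}$ gives \eqref{gauge}. \qed

\subsection{A local law}
In this subsection $s$ is any interior slope, and $\Gamma$ agrees with $\cG$ in a neighbourhood of all sets that appear. Write $\pi_e=\mathbb P(e\in M)$ and $\nabla g(e)=g(b)-g(w)$. Extend $g$ to the plane by bilinear interpolation of its values at the translates of one vertex. The field $\Xi=-(\nabla g)^\perp$ is divergence free.

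\begin{lemma}\label{lem:bv}
There are $\varepsilon_0,C>0$, depending on $s$, such that the following holds. If $R\ge1/\varepsilon_0$ and $\osc_{D_R}(\bar h-s\cdot x)\le\varepsilon_0R$, then $\sum_{e\subset D_{R/2}}|\nabla g(e)|\le CR^2$.
\end{lemma}
\begin{proof}
By Assumption \ref{ass}, there is a periodic fractional cover $j$ of slope $s$ with all $j_e\ge c>0$. The flux of $\pi-j$ along a path in $D_R$ is at most $\varepsilon_0R+C$ in modulus, and it vanishes for closed paths.

Fix a level $a$ that is not a value of $g$. The edges joining $\{g>a\}$ to $\{g<a\}$ form edge-disjoint dual paths with $\{g>a\}$ on their left. Each path is closed or ends at $\partial D_R$. Put $m_a(e)=1$ if $g(b)>a>g(w)$, put $m_a(e)=\pi_e$ if $g(w)>a>g(b)$, and put $m_a(e)=0$ otherwise. Along one of the paths, the sum of $j_e$ over edges of the second kind is at most $\sum m_a(e)+|\text{flux}|$. Hence
\[
c\cdot\text{length}\le2\sum m_a(e)+|\text{flux}| .
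\]
A non-closed path that meets $D_{R/2}$ has length at least $c'R$, so for small $\varepsilon_0$ the flux is absorbed by the left side. The number of edges in $D_{R/2}$ that are cut at level $a$ is therefore at most $C\sum_{e\subset D_R}m_a(e)$. By \eqref{gauge}, $\nabla g(e)\le C$ and $\pi_e\le Ce^{\nabla g(e)}$, so $\int m_a(e)\,da\le C$. Integrating over $a$ completes the proof.
\end{proof}

In the next two lemmas, $\mathcal C$ is a compact set of interior non-integer slopes.

\begin{lemma}\label{lem:mono}
For $s'\in\mathcal C$ and every square $\Lambda$ of side $\ell\ge2$ with sides parallel to the axes,
\begin{equation}\label{mono}
\int_\Lambda(\nabla\bar h-s')\cdot(\Xi-\nabla\sigma(s'))\ge-C\Big(\ell\log\ell+\sum_{e\ \mathrm{near}\ \partial\Lambda}|\nabla g(e)|\Big),
\end{equation}
where ``near'' means within a bounded distance.
\end{lemma}
\begin{proof}
Let $O_{s'}=\{B\}$. Let $Z$ be the direct sum of the matrices $K_\Gamma(w,b)e^{g(b)-g(w)}$ and $K(w,b)e^{B\cdot(x_b-x_w)}$. By \eqref{gauge} and (F1), $Z$ has a two-sided inverse, and both $Z$ and $Z^{-1}$ have bounded entries. Form $Z'$ by exchanging, between the two summands, the entries of the edges inside $\Lambda$. With $a_e=B\cdot(x_b-x_w)-\nabla g(e)$ for these edges, \eqref{det} gives
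\[
\det(Z^{-1}Z')=\E\,e^{\sum_{e\in M}a_e}\cdot\E_{\mu_{s'}}e^{-\sum_{e\in M}a_e}.
\]
All determinants here are of matrices that differ from the identity in finitely many columns.

Now exchange the two copies of the vertices of $\Lambda$ in the rows and columns of $Z'$. This can only change the sign of the determinant. The resulting matrix differs from $Z$ in $O(\ell)$ bounded entries, which come from the edges that cross $\partial\Lambda$. Hence $|\det(Z^{-1}Z')|\le(C\ell)^{C\ell}$, and Jensen's inequality gives
\[
\sum_{e\subset\Lambda}\big(\pi_e-\mu_{s'}(e\in M)\big)\big(\nabla g(e)-B\cdot(x_b-x_w)\big)\ge-C\ell\log\ell .
\]
The first factor consists of the increments of a function on faces which equals $k=\bar h-s'\cdot x$ up to $O(1)$. The second consists of the increments of $u=g-B\cdot x$. After summation by parts, the left side is a Riemann--Stieltjes sum for $\oint_{\partial\Lambda}k\,du$. As $k$ is Lipschitz, it differs from this integral by $O(\ell+\sum_{e\ \mathrm{near}\ \partial\Lambda}|\nabla g(e)|)$. By Stokes' theorem, the integral is the left side of \eqref{mono}.
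\end{proof}

\begin{lemma}\label{lem:comp}
Suppose that $r$ is large and $\sum_{e\subset D_{2r}(x_0)}|\nabla g(e)|\le C_1r^2$. Let $E\subset D_r(x_0)$ be an ellipse, and let $\phi\in C^2(\overline E)$ satisfy $\nabla\phi\in\mathcal C$ and $|D^2\phi|\le r^{-0.9}$. If $\phi\le\bar h$ on $\partial E$ and $\dv\nabla\sigma(\nabla\phi)\ge r^{-1.04}$, then $\phi\le\bar h+Cr^{0.91}$ in $E$. Likewise, if $\phi\ge\bar h$ on $\partial E$ and $\dv\nabla\sigma(\nabla\phi)\le-r^{-1.04}$, then $\phi\ge\bar h-Cr^{0.91}$ in $E$.
\end{lemma}
\begin{proof}
Let $\zeta=(\phi-\bar h)_+$, extended by zero. It is Lipschitz and at most $Cr$. Apply \eqref{mono} to the square of side $\ell=\sqrt r$ centred at $x$, with $s'=\nabla\phi(x)$. Multiply by $\zeta(x)/\ell^2$ and integrate over $x$. The right side becomes $O(r^{2.5}\log r)$.

On the left, the factors that depend on $x$ are products of $\zeta$ with smooth functions of $\nabla\phi$. They have Lipschitz constant $O(r^{0.1})$. Evaluating them at the point of integration in the square, instead of at $x$, costs $O(\ell r^{0.1}r^2)$. Since $\dv\Xi=0$, we obtain
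\[
-Cr^{2.6}\le\int\zeta\,\nabla(\bar h-\phi)\cdot(\Xi-\nabla\sigma(\nabla\phi))=-\frac12\int\zeta^2\dv\nabla\sigma(\nabla\phi).
\]
As $\int\zeta^2\ge c(\max\zeta)^4$, the first claim follows. For the second, take $\zeta=(\bar h-\phi)_+$.
\end{proof}

\begin{proposition}\label{prop:local}
For each interior $s$ and each $\delta>0$ there are $\varepsilon,C>0$ with the following property. If $R\ge1/\varepsilon$ and $\osc_{D_R}(\bar h-s\cdot x)\le\varepsilon R$, then for $x,x'\in D_{R/8}$,
\begin{align}
|\bar h(x)-\bar h(x')-s\cdot(x-x')|&\le\delta|x-x'|+C,\label{lawh}\\
g(x)-g(x')&\le\tau_s(x-x')+\delta|x-x'|+C.\label{lawg}
\end{align}
Moreover, $|\nabla g(e)|$ is bounded in $D_{R/8}$ by a constant that depends only on $s$.
\end{proposition}
\begin{proof}
We may assume that $\delta\le\varepsilon_0/4$ and that $\mathcal C=\{s':\delta/4\le|s'-s|\le2\delta\}$ consists of interior non-integer slopes. Let $k=\bar h-s\cdot x$, with Lipschitz constant $C_0$. We take $L$ large and then $\varepsilon$ small. In Steps 1 and 2, constants do not depend on $L$, $\varepsilon$ or $R$.

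\emph{Step 1: doubling.} Let $\kappa(r)=r^{-1/300}+(r/R)^{1/300}$. Define $\omega$ by $\omega(0)=0$, $\omega'(0)=\delta$, $\omega''(r)=-\kappa(r)/r$ on $[L,R/L]$, and $\omega''=0$ elsewhere. For large $L$ we have $\omega'\ge\delta/2$, and $\kappa$ is as small as we wish on $[L,R/L]$. Fix $z\in D_{R/4}$, and put $\theta(x)=16\varepsilon|x-z|^2/R$ and
\[
\Theta(x,x')=k(x)-k(x')-\omega(|x-x'|)-\theta(x)-\theta(x').
\]
We claim that $\Theta\le2C_0L$ on $\overline D_R\times\overline D_R$. Taking $x'=z$, this gives \eqref{lawh} in $D_{R/4}$, with $2\delta$ in place of $\delta$.

Suppose that the maximum is larger. Let it be attained at $(x_1,x_2)$, and put $r=|x_1-x_2|$ and $\kappa=\kappa(r)$. Then $x_1,x_2\in\overline D_{R/2}$ and $2L<r\le2\varepsilon R/\delta$. Also $\max\Theta+\theta(x_1)+\theta(x_2)\le C_0r$, which implies $|\nabla\theta(x_i)|\le C\sqrt{r/R}\le C\kappa^{150}$. For a fixed $C_2$, the inequality $\Theta\le\max\Theta$ bounds the oscillation of $k$ in $D_{C_2r}(x_1)$ by $(6C_0+2\delta C_2)r$. This is at most $\varepsilon_0C_2r$ if $C_2$ is large. By Lemma \ref{lem:bv}, Lemma \ref{lem:comp} applies at $x_1$ and at $x_2$.

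\emph{Step 2: reflection.} Let $\rho=\kappa^{10}r$ and $m=\rho^2/r$. Let $n$ be the gradient, and $2Q$ the Hessian form, of $\omega(|\cdot|)$ at $x_1-x_2$. Thus $|Q(a)|\le C|a|^2/r$, and $Q(a)=-\kappa|a|^2/(2r)$ for $a$ parallel to $x_1-x_2$. Put
\[
k_1(a)=k(x_1+a)-k(x_1)-(n+\nabla\theta(x_1))\cdot a,\qquad k_2(a)=k(x_2+a)-k(x_2)-(n-\nabla\theta(x_2))\cdot a .
\]
By maximality and Taylor's formula,
\[
k_1(a)-k_2(a')\le Q(a-a')+C\kappa^2m\qquad(|a|,|a'|\le2\rho).
\]
The function $\min_{|a'|\le2\rho}(k_2(a')+Q(a-a'))$ is $O(m)$ and has Lipschitz constant $O(m/\rho)$. Mollify it at the scale $\kappa^2\rho$ to obtain $\phi_0$. Its derivatives of order $i\le3$ are $O(\kappa^{-4}m\rho^{-i})$. For $|a|,|a'|\le\rho$ we have
\begin{equation}\label{between}
k_1(a)\le\phi_0(a)+C\kappa^2m,\qquad k_2(a')\ge\phi_0(a)-Q(a-a')-C\kappa^2m .
\end{equation}
Choose the Euclidean structure in which $\tr(D^2\sigma(s+n)D^2\,\cdot)$ is the Laplacian. Let $E\subset D_\rho$ be a disc about $0$ for this structure, of size comparable to $\rho$. Let $\iota$ be its reflection that reverses the direction of $x_1-x_2$. Let $U_1$ and $U_2$ be harmonic in $E$, with boundary values $\phi_0(a)$ and $\phi_0(\iota a)-Q(\iota a-a)$.

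Schauder estimates give $|\nabla U_i|\le C\kappa^6$ and $|D^2U_i|\le C\kappa^{-4}/r$. Hence the functions $(s+n\pm\nabla\theta(x_i))\cdot a+U_i(a)$ have gradients in $\mathcal C$, and $|\dv\nabla\sigma(\nabla\,\cdot)|\le C\kappa^2/r$ for them. Adding a quadratic polynomial of size $O(\kappa^2m)$ makes this expression at least $\kappa^2/r$, or at most $-\kappa^2/r$, as we please. Since $r^{0.91}\le\kappa^2m$, Lemma \ref{lem:comp} and \eqref{between} give
\[
0=k_1(0)\le U_1(0)+C\kappa^2m,\qquad 0=k_2(0)\ge U_2(0)-C\kappa^2m .
\]
But $U_1(0)-U_2(0)$ is the mean of $Q(\iota a-a)$ over $\partial E$, which is at most $-c\kappa m$. For small $\kappa$ this is a contradiction, and \eqref{lawh} follows.

\emph{Step 3: the gauge.} Use \eqref{lawh} with a fixed small $\delta$, and Lemma \ref{lem:bv} at a fixed large scale. This bounds $|\nabla g(e)|$ in $D_{R/5}$.

Next consider any sequence of discs of radii $2\ell\to\infty$ on which $\nabla g$ obeys this bound and $\osc k=o(\ell)$. Let $S$ be a limit of the rescaled functions $g/\ell$, after centring. The integral of $\nabla k\cdot\Xi$ over a square is a boundary term of size $o(\ell^2)$. So \eqref{mono} gives $(s'-s)^\perp\cdot(\nabla S-B')\le0$ almost everywhere, for each interior non-integer $s'$ with $O_{s'}=\{B'\}$. Letting $s'\to s$ along rays, we get $\nabla S\in O_s$ almost everywhere.

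Hence, for given $\delta$, we have $g(x)-g(x')\le\tau_s(x-x')+\delta\ell$ for $|x-x'|=\ell$, provided that $\ell$ is large and $\osc_{D_{2\ell}(x')}k/\ell$ is small. By \eqref{lawh} with a smaller $\delta$, this holds for a fixed $\ell$ and all $x'\in D_{R/8}$. Summing along a segment gives \eqref{lawg}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
By Proposition \ref{prop:local} and \eqref{gauge}, every subsequence has a further subsequence along which $g_n-g_n(0)\to g$ and $K_{\Gamma_n}^{-1}\to\widehat G$ pointwise. The matrix $\widehat G$ is a two-sided inverse of $K$. The limits satisfy \eqref{gauge}, and they satisfy \eqref{lawh} and \eqref{lawg} in the whole plane for every $\delta$. We must show that $\sC=\widehat G-G$ vanishes.

Put $\tau_\delta=\tau+\delta|\cdot|$. For every $\delta>0$, $\sC$ lies in the Banach space of matrices $X$ with
\[
KX=0,\qquad XK=0,\qquad |X(b,w)|\le Ce^{\tau_\delta(x_b)+\tau_\delta(-x_w)} .
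\]
The Banach algebra $\ell^1(\Z^2,e^{\tau_\delta})$ acts on this space through the translations $\mathsf U_n$ of the first variable, and $P$ acts as zero. The characters of the algebra are $n\mapsto e^{n\cdot\lambda}$ with $\operatorname{dist}(\re\lambda,O)\le\delta$. By Gelfand's theory, the spectrum of $\mathsf U_n$ consists of numbers $e^{n\cdot\lambda}$ with such $\lambda$ and with $P(\lambda)=0$. By (F2), for small $\delta$ it lies in an arbitrarily small neighbourhood of a compact interval in $(0,\infty)$. The same holds for the translations $\mathsf U_n'$ of the second variable.

Let $\mathsf U$ be either $\mathsf U_n\mathsf U_n'$ or a positive multiple of $\mathsf U_n$. We claim that
\begin{equation}\label{const}
\text{if the sequence }a_j=(\mathsf U^j\sC)(b,w),\ j\in\Z,\text{ is bounded, then it is constant.}
\end{equation}
Indeed, the series $\sum_{j\ge0}a_jz^{-j-1}$ and $-\sum_{j<0}a_jz^{-j-1}$ converge outside and inside the unit circle, respectively. Both represent $((z-\mathsf U)^{-1}\sC)(b,w)$. So they continue each other through every point of the circle other than $1$. The Fourier transform of $(a_j)$ is thus supported at one point, and $(a_j)$ is a bounded polynomial.

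Since $g$ is Lipschitz, \eqref{const} applies to $\mathsf U_n\mathsf U_n'$. Hence $\sC$ and $\widehat G$ are translation invariant. Consequently $|\widehat G(b+n,w)|\le Ce^{g(x+n)-g(x)}$ for every $x\in\Z^2$. Take an invariant mean of the exponent over $x$. The result is additive in $n$, so it equals $B\cdot n$ for some $B$, and $B\in\overline O$ by \eqref{lawg}. Thus $|\widehat G(b+n,w)|\le Ce^{B\cdot n}$.

By \eqref{Gdecay}, $G(b+jn,w)e^{-jB\cdot n}$ is also bounded in $j$, unless $B\in\partial O$ and $n$ is normal to $\partial O$ at $B$. Choose a basis of $\Z^2$ that avoids this direction. Then \eqref{const} gives $\sC(b+n,w)=e^{B\cdot n}\sC(b,w)$ for all $n$.

The restriction of $\sC$ to one cell is therefore annihilated by $K(B)$ on both sides. So either it vanishes, or $B\in\partial O$ and it equals $c\adj K(B)$. In the second case, the slope of the limiting measure differs from $s$ by a vector whose rotation is $c\tr(\adj K\,\nabla K)(B)=c\nabla P(B)$. By \eqref{lawh} this difference is zero. Hence $c=0$. \qed

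\section{Proof of Theorem \ref{thm:airy}}\label{sec:airy}

We write $K^{-1}$ for $K_{\Gamma_N}^{-1}$. We may pass to subsequences: the assertion is that the infimum over the centre $x_N$ of a suitable distance to the limit tends to zero. After a translation, $x_*=0$ and $f(p)=p^3/3$.

\subsection{Plane waves and fluxes}
Complete $e_1$ to a basis of $\Z^2$ in which the positive $t$-axis has positive second coordinate, and orient the plane by this basis. Then $(y,t)$ is positively oriented and $\lambda_1'(0)>0$. By \eqref{coord}, $\tau(x)=B_*\cdot x$ exactly on the negative $t$-axis, and $B_*+(0,\eta)\in O$ for small $\eta>0$. The matrix $\adj K(\lambda(p))$ has rank one, so there are real analytic vectors $v,v^*$ with
\begin{equation}\label{vv}
v_b(p)v_w^*(p)=\lambda_1'(p)\,\frac{\adj K(\lambda(p))(b,w)}{\partial_2P(\lambda(p))} .
\end{equation}
Put $\psi_b(p)=v_b(p)e^{\lambda(p)\cdot x_b}$ and $\psi_w^*(p)=v_w^*(p)e^{-\lambda(p)\cdot x_w}$, so that $K\psi=0$ and $\psi^*K=0$. Let $B(q)=\re\lambda(q)$. Moving the $\lambda_2$-contour and taking residues gives, for small $q$ in the upper half-plane,
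\begin{equation}\label{res}
G(b,w)=G_{B(q)}(b,w)+\frac1{2\pi i}\int_{\bar q}^q\psi_b(p)\psi_w^*(p)\,dp .
\end{equation}

For a dual path $\alpha$, let $K_\alpha$ have the entries $\pm K(w,b)$ on the edges that $\alpha$ crosses, with the signs of the flux, and zero entries elsewhere. If $\alpha$ is closed, with winding number $\chi$, then $K_\alpha=K\chi-\chi K$. If $\alpha$ winds once around $b$, respectively $w$, this gives Green's formulas
\begin{equation}\label{green}
K^{-1}(b,\cdot)=G(b,\cdot)\chi+G(b,\cdot)K_\alpha K^{-1},\qquad K^{-1}(\cdot,w)=\chi G(\cdot,w)-K^{-1}K_\alpha G(\cdot,w).
\end{equation}

The flux $\psi^*(q)K_\alpha\psi(p)$ depends only on the endpoints of $\alpha$. Let $\Psi_x(q,p)$ be its value for a path from the face $x$ to $x+e_1$, divided by $e^{\lambda_1(p)-\lambda_1(q)}-1$. Then $\Psi$ is a primitive of this flux. For $q=p$, the flux over one period is $v^*\partial_2K\,v=\lambda_1'(p)$. Hence $(p-q)\Psi_x(q,p)$ is holomorphic near $(0,0)$, equals $1$ on the diagonal, and is $O(e^{(B(p)-B(q))\cdot x})$.

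\subsection{Choice of the gauge}
Let $p_\pm(x)$ be the critical points of $\Phi(\cdot\,;x)$, with $p_-\le p_+$ in the facet. Put $S^\mp(x)=\Phi(p_\pm(x);x)$ and $\bar S=(S^++S^-)/2$. The function $\bar S$ is real analytic near $0$, and $\nabla\bar S=(\lambda(p_+)+\lambda(p_-))/2$ lies in $O$ in the interior of the facet. By \eqref{coord}, $u=\bar S-B_*\cdot x$ satisfies
\begin{equation}\label{saddle}
u=-ty+O(|x|^3),\qquad u\sim\tfrac23t^3\ \text{ on }y=0,\qquad u\sim-\tfrac13t^3\ \text{ on the boundary of the facet}.
\end{equation}
Let $D$ be a small disc about $0$ in the coordinates $(t,y)$. Then $u$ has four simple zeros on $\partial D$, which we call \emph{corners}. None of them is on the boundary of the facet.

\begin{lemma}\label{lem:gauge}
Along a subsequence, for every small $D$, there are uniformly Lipschitz functions $\tilde g$ on $3ND$ such that:
\begin{itemize}
\item[(i)] $|K^{-1}(b,w)|\le Ne^{\tilde g(x_b)-\tilde g(x_w)}$ there;
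\item[(ii)] $\tilde g(Nx)=N\bar S(x)+o(N)$ uniformly;
\item[(iii)] for $B$ close to $B_*$, the function $\tilde g-B\cdot x$ is monotone up to a bounded error on the dilate by $N$ of a fixed arc of $\partial D$ around each corner, in the same direction as $u$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1.} Near the tangent segment of Assumption \ref{ass:gen}, $h^*$ is $C^1$ with interior slopes. By Proposition \ref{prop:local}, the functions $g$ are uniformly Lipschitz there. Along a subsequence $(g(Nx)-g(0))/N\to S(x)$, with $\nabla S\in O_{\nabla h^*}$ almost everywhere. We normalize $g(0)=0$. Thus $S=\bar S$ on the rough side of $0$. In the facet $S$ is \emph{admissible}, meaning that $\nabla S\in\overline O$. A point of the facet near $0$ lies on two tangents to its boundary, and $S-\Phi(p;\cdot)$ is non-decreasing in $t$ along the tangent with parameter $p$. Hence $S^-\le S\le S^+$ near $0$, and $S$ is differentiable at $0$ with gradient $B_*$.

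We have $S\le\tau$ on the negative half of the tangent segment, and we claim that strict inequality holds at some interior point $z_-$ of it. Otherwise let $z_1$ be its far end and $z_0$ its midpoint. On the boundary of the facet near $z_1$, the function $S(z)-\tau(z-z_0)$ has a maximum at $z_1$. Let $B_1\in\partial O$ be the gradient of $S$ at $z_1$ from the rough side. The tangent to the facet at $z_1$ is normal to $\partial O$ at $B_1$, and by differentiation it is orthogonal to $B_1-B_*$. Strict convexity of $O$ gives $B_1=B_*$, which contradicts transversality.

\emph{Step 2.} Call $g'$ a \emph{gauge} if $|K^{-1}(b,w)|\le Ce^{g'(x_b)-g'(x_w)}$ near the dilated segment. Let $g'$ be a Lipschitz gauge, $U$ an open set, and $W$ a Lipschitz function on $\overline U$ with gradient in a compact subset of $O$. Write $W_N(x)=NW(x/N)$, and suppose that $W_N\ge g'+cN$ on $N\partial U$. We claim that replacing $g'$ by $g''=\min(g',W_N)$ in $NU$ produces a gauge.

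Fix $w$, and let $b$ maximize $|K^{-1}(b,w)|e^{-W_N(x_b)}$ in $NU$. Let $\ell$ be a large constant. If $b$ is within distance $2\ell$ of the boundary, the maximum is at most $Ce^{-g'(x_w)}$. Otherwise use \eqref{green} on the circle of radius $\ell$ about $b$. By \eqref{Gdecay}, the boundary term contributes at most half of the maximum. The other term is present only if $w$ is inside the circle, and it contributes at most $Ce^{-W_N(x_w)}$. In both cases the maximum is at most $Ce^{-g''(x_w)}$, which proves the claim. By symmetry, we may take $\max(g',W_N)$ if $W_N\le g'-cN$ on $N\partial U$.

\emph{Step 3.} Let $U$ be the intersection of the interior of the facet with a thin rectangle around the $t$-axis, which extends from $z_-$ to slightly beyond $0$. Let $d(x,z)$ be the least $\tau$-length of a path from $x$ to $z$ in $\overline U$; we may normalize $0\in O$ in this step. The function $S^\sharp(x)=\max_{z\in\partial U}(S(z)-d(x,z))$ is admissible and equals $S$ on $\partial U$. We claim that $S^\sharp=S^-$ near $0$.

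Following a tangent to the boundary of the facet gives $S^\sharp\ge S^-$. An optimal path is straight until it first meets $\partial U$, so $S^\sharp(x)=S(z)-\tau(z-x)$ for some $z\in\partial U$ with $[x,z]\subset\overline U$. If $z$ is close to $0$, then $S(z)=S^-(z)$, and $S^\sharp(x)\le S^-(x)$ because $S^-$ is admissible. Suppose that $z$ stays away from $0$ along a sequence $x\to0$. In the limit we obtain a segment $[0,z]\subset\overline U$, with $z\in\partial U$, on which $S=\tau$. Since $\nabla S(0)=B_*$, this segment lies on the negative $t$-axis. Then $z=z_-$, contradicting Step 1.

Apply Step 2 with $W=(1-\varepsilon')S^\sharp+\varepsilon$, where $\varepsilon'\ll\varepsilon$. This gives a gauge that equals $g$ on the rough side, and equals $N(S^-+O(\varepsilon))$ in the facet near $0$. The positive half of the tangent gives in the same way a gauge close to $NS^+$. Their average $g'$ is a gauge, and it is $N(\bar S+O(\varepsilon))$ on $3ND$.

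\emph{Step 4.} Around each corner in the facet, apply both versions of Step 2 in a small disc, with $W=\bar S\pm C\varepsilon\chi_0$. Here $\chi_0$ is smooth, vanishes near the corner, and equals $1$ near the boundary of the disc. The resulting gauge $\tilde g$ is exactly the dilate of $\bar S$ near these corners, so (iii) holds there. At a corner in the rough region $\tilde g=g$, and (iii) follows from \eqref{lawg}, because $\tau_{s'}$ is linear for the slope $s'$ at that corner. Finally let $\varepsilon\to0$ so slowly that the constant of the gauge stays below $N$.
\end{proof}

\subsection{A scalar kernel on the spectral curve}
Let $a_1,a_1^*,a_2,a_2^*$ be the points of $\partial D$ in the directions $(t,y)=(-1,0)$, $(-1,1)$, $(1,1)$, $(1,0)$. By \eqref{saddle}, $u<0$ at $a_1,a_2$ and $u>0$ at $a_1^*,a_2^*$, and these points lie in the four different sectors of the saddle. Fix a path $\beta$ from $a_2$ to $a_1$ in $2D\setminus D$ that passes around $a_2^*$ and stays in $\{y\le0\}\cup\{t\ge y\}$. Let $\beta^*$, from $a_2^*$ to $a_1^*$, be its mirror image under $t\mapsto-t$. We identify each path with a dual path within bounded distance of its dilate by $N$.

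Let $\alpha$ join $a_1$ to $a_2$ in $\overline D$, away from $a_1^*,a_2^*$. Let $\alpha^*$ join $a_1^*$ to $a_2^*$ in $\overline D$, away from $a_1,a_2$. With $\chi$ the winding number of $\alpha\cup\beta$, define
\begin{equation}\label{R}
\cR_N(q,p)=\psi^*(q)K_\alpha K^{-1}K_{\alpha^*}\psi(p)+\Big[\psi^*(q)\chi K_{\alpha^*}\psi(p)-\Psi_{a_2^*}(q,p)\Big].
\end{equation}
This does not depend on $\alpha$ or $\alpha^*$. Indeed, changing $\alpha$ by a closed path with winding number $\chi'$ changes the first term by $-\psi^*\chi'K_{\alpha^*}\psi$, and the bracket by the opposite amount. Changing $\alpha^*$ in the same way changes the first term by $\psi^*K_\alpha\chi'\psi$. It changes the bracket by $\psi^*\chi K\chi'\psi=-\psi^*K_\alpha\chi'\psi$, since $\chi'$ vanishes near $\beta$. Summation by parts along $\alpha^*$ shows that the bracket is a sum of terms $\pm\Psi_x$, at faces $x$ common to $\alpha$ and $\alpha^*$.

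\begin{lemma}\label{lem:R}
For small $\varrho>0$ and $|p|,|q|\le\varrho$,
\[
\cR_N(q,p)=e^{f_N(q)-f_N(p)}\,\frac{r_N(q,p)}{q-p}.
\]
Here $f_N$ and $r_N$ are holomorphic and real for real arguments. They satisfy $f_N/N\to f$ uniformly, $r_N(p,p)=1$, and $|r_N|\le N^C$.
\end{lemma}
\begin{proof}
For $|q|\le2\varrho$ put $u_q=\tilde g-B(q)\cdot x$. Let $\gamma(q)$ be the infimum of $\max_\alpha u_q$ over all paths $\alpha$ from $a_1$ to $a_2$ in $\overline D$. By Lemma \ref{lem:gauge}(ii), $\gamma(q)/N$ converges uniformly to the saddle value of $\bar S-B(q)\cdot x$. For non-real $q$ the saddle is the point $x$ with $\{p_\pm(x)\}=\{q,\bar q\}$, so this value is $\re f(q)$. By continuity the same holds for real $q$.

The closed set $\{u_q\ge\gamma(q)\}$ separates $a_1$ from $a_2$ in the disc. It therefore contains a continuum that meets both arcs of $\partial D$ between $a_1$ and $a_2$. If $\varrho$ is small, then by Lemma \ref{lem:gauge}(ii) and (iii) we can continue along these arcs to $a_1^*$ and $a_2^*$, while $u_q\ge\gamma(q)-C$.

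Thus we can choose in \eqref{R} simple dual paths with $u_q\le\gamma(q)+C$ on $\alpha$, and $u_p\ge\gamma(p)-C$ on $\alpha^*$. They have $O(N^2)$ edges. At a common face, $(B(p)-B(q))\cdot x=u_q-u_p\le\gamma(q)-\gamma(p)+C$. With Lemma \ref{lem:gauge}(i), we see that the holomorphic function $r(q,p)=(q-p)\cR_N(q,p)$ satisfies
\[
|r(q,p)|\le N^Ce^{\gamma(q)-\gamma(p)},\qquad r(p,p)=1 .
\]
Consequently $\sup_p(\log|r(q,p)|+\gamma(p))$ is a subharmonic function of $q$ that lies between $\gamma$ and $\gamma+C\log N$. Likewise $\sup_q(\log|r(q,p)|-\gamma(q))$ is a subharmonic function of $p$ that lies between $-\gamma$ and $-\gamma+C\log N$. By the maximum principle, $\gamma$ is within $C\log N$ of the harmonic function with the same values on $|q|=2\varrho$. Since $\gamma(\bar q)=\gamma(q)$, this harmonic function is $\re f_N$ for a holomorphic $f_N$ that is real on the real axis.
\end{proof}

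\subsection{A double contour integral}
Let $\Sigma$ run from $\varrho e^{-i\pi/3}$ through $0$ to $q_1=\varrho e^{i\pi/3}$ along two segments. Let $\Sigma^*$ run likewise from $\varrho e^{-2i\pi/3}$ to $\varrho e^{2i\pi/3}$. Put $\sC=K^{-1}-G$.

\begin{lemma}\label{lem:int}
For small $\varrho$, uniformly for $b,w$ at distance $o(N)$ from the origin,
\[
\sC(b,w)=-\frac1{(2\pi i)^2}\int_\Sigma dq\int_{\Sigma^*}dp\;\psi_b(q)\,\cR_N(q,p)\,\psi_w^*(p)+O\big(N^{-1}e^{B_*\cdot(x_b-x_w)}\big).
\]
\end{lemma}
\begin{proof}
All sizes below are relative to $e^{B_*\cdot(x_b-x_w)}$. Fix $d\ll\varrho^2$. In the coordinates $(t,y)$, let $\alpha$ be the polygonal path through $a_1$, $(-d,0)$, $(0,d)$, $a_2$, and let $\alpha^*$ be its mirror image. Use \eqref{green} in both variables, with the loops $\alpha\cup\beta$ and $\alpha^*\cup\beta^*$:
\[
\sC(b,w)=G(b,\cdot)K_{\alpha\cup\beta}\,\chi^*G(\cdot,w)-G(b,\cdot)K_{\alpha\cup\beta}K^{-1}K_{\alpha^*\cup\beta^*}G(\cdot,w).
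\]
The first term is exponentially small by \eqref{Gdecay}, since $\tau(x)+\tau(-x)>0$ on the loop.

In the second term, decompose $G(b,\cdot)$ on $\alpha$ by \eqref{res} with $q=q_1$. We bound the three resulting pieces after multiplication by $e^{\tilde g-B_*\cdot x_b}$.
\begin{itemize}
\item On $\beta$, the exponent for $G$ is at most $N(\bar S-\tau+o(1))\le-cN$. For $y\le0$ this holds because $\nabla\bar S\in O$ along $(0,x]$. For $t\ge y\ge0$ it holds because $\tau-B_*\cdot x\ge c|x|$.
\item On $\alpha$, the exponent for $G_{B(q_1)}$ is $N\big(u-\frac12\varrho y+\frac12\varrho^2t+O(\varrho^3|x|)+o(1)\big)$. By \eqref{saddle} it is at most $-c\varrho^2dN$.
\item On $\alpha$ we have $u\le Cd^2$, so the exponent for $G$ is at most $Cd^2N$. The same then holds for the integral in \eqref{res}.
\end{itemize}
The mirror estimates hold for $G(\cdot,w)$, with $\Sigma^*$ in place of $\Sigma$. By Lemma \ref{lem:gauge}(i) and the choice of $d$, all products are exponentially small except that of the two integrals.

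This last product is the asserted double integral, with $\cR_N$ replaced by the first term of \eqref{R}. The bracket in \eqref{R} consists of boundedly many terms $\pm\Psi_x$, with $x$ near $N(0,d)$. Each of them contributes at most $C\iint e^{-cN(|p|+|q|)}|p-q|^{-1}|dp||dq|=O(N^{-1})$.
\end{proof}

\subsection{The scaling limit}
Define $x_N$ by requiring that the first two derivatives of $f_N(p)+\lambda(p)\cdot x_N$ vanish at $0$. These are two real linear equations, with a unique solution by (F2), and $x_N=o(N)$. After subtracting its value at $0$, this function equals $Np^3(\frac13+o(1))$, uniformly for $|p|\le\varrho$.

Let $M_N(\delta)\ge1$ be the maximum of $|r_N|$ for $|p|,|q|\le\delta$, and let $M_N=M_N(N^{-1/3})$. The function $\log M_N(\delta)$ is convex in $\log\delta$ and at most $C\log N$. Hence
\[
M_N(\delta)\le M_N\,(\delta N^{1/3})^{C'}\qquad(N^{-1/3}\le\delta\le\varrho).
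\]
Along a subsequence, $1/M_N\to m\in[0,1]$, and $r_N(N^{-1/3}u,N^{-1/3}v)/M_N$ converges to a real polynomial $r$ with maximum $1$ on the unit bidisc. It has the form $r=m+(u-v)Q(u,v)$. By Lemmas \ref{lem:R} and \ref{lem:int} and dominated convergence,
\begin{equation}\label{limit}
\sC(b,w)=-M_NN^{-1/3}e^{B_*\cdot(x_b-x_w)}\big(v_bv_w^*\,\cK_r(T,Y;T',Y')+o(1)\big).
\end{equation}
To prove (a) we must show that $Q=0$, since then $m=1$ and $r=1$. We deduce this from the positivity of a variance.

With the notation of Lemma \ref{lem:T}, formula \eqref{det} gives
\begin{equation}\label{laplace}
\E\,e^{zH_N}=\E_\mu e^{zH_N}\cdot\det(I+\sT(z)\sC).
\end{equation}
Take the second derivative of the logarithm at $z=0$ and divide by $M_N^2$. By \eqref{limit} and Lemma \ref{lem:T}, the kernel $\cK=\cK_r(T,\cdot\,;T,\cdot)$ satisfies
\begin{equation}\label{var}
m\tr(\varphi^2\cK)-\tr(\varphi\cK\varphi\cK)\ge0\qquad\text{for all }T\in\R,\ \varphi\in C_c^\infty(\R).
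\end{equation}
Shift $u$ and $v$ by $T$ in \eqref{Kr}. Up to a conjugation and a translation in $Y$, we get $\cK=m\mathsf A+\mathsf F$. Here $\mathsf A(Y,Y')=\int_0^\infty\Ai(s-Y)\Ai(s-Y')\,ds$ is an orthogonal projection, and
\[
\mathsf F(Y,Y')=Q(\partial_Y-T,-\partial_{Y'}-T)\Ai(-Y)\Ai(-Y').
\]
By approximation, \eqref{var} holds for $\varphi=e^{-aY}$ with $a>0$. We use the identity \cite{Ok}
\begin{equation}\label{ok}
\int e^{-aY}\Ai(s-Y)\Ai(s'-Y)\,dY=\frac{e^{a^3/12}}{2\pi}\int e^{-a\xi^2-s(i\xi+a/2)+s'(i\xi-a/2)}\,d\xi
\end{equation}
and its derivatives in $s$ and $s'$. Suppose that $Q\ne0$, and let $Q_k$ be its leading homogeneous part, of degree $k$. Take $T=-T_0a^{-1/2}$ and let $a\to0$. There are three kinds of terms in \eqref{var}.

First, $\tr(\varphi^2\mathsf A)-\tr(\varphi\mathsf A\varphi\mathsf A)$ is the integral of the square of \eqref{ok} over $s>0>s'$, and this is $O(1)$.

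Second, \eqref{ok} gives $\|\varphi\,\partial^j\Ai(-\cdot)\|_2^2=O(a^{-j-1/2})$. So the trace norm of $\varphi\mathsf F\varphi$ is $O(a^{-(k+1)/2})$, and the terms linear in $\mathsf F$ obey the same bound.

Third, again by \eqref{ok},
\[
a^{k+1}\tr(\varphi\mathsf F\varphi\mathsf F)\to\frac1{4\pi^2}\iint Q_k(T_0+i\xi,T_0+i\eta)\,Q_k(T_0+i\eta,T_0+i\xi)\,e^{-\xi^2-\eta^2}d\xi\,d\eta .
\]
Write $Q_k=(u-v)^j\widetilde Q$ with $\widetilde Q(1,1)\ne0$. As a polynomial in $T_0$, the product in the integrand has leading term $(\xi-\eta)^{2j}\widetilde Q(1,1)^2T_0^{2(k-j)}$. The limit is thus positive for large $T_0$. Then \eqref{var} fails for small $a$. Hence $Q=0$, and (a) is proved.

For (b), consider finitely many distinct times. For $T>T'$, use \eqref{res} with $q=i\varrho$. It shows that $G(b,w)$ equals $N^{-1/3}e^{B_*\cdot(x_b-x_w)}$ times the sum of $o(1)$ and $v_bv^*_w$ times the heat kernel in \eqref{ext}. For $T<T'$, $G$ is negligible by \eqref{Gdecay}. Now split $K^{-1}$ on the union of the paths into the blocks of $G$ within each path and a remainder $\sC'$. Then $\sC'$ has the form \eqref{limit}, with $M_N=1$ and kernel $\cK^{\rm ext}$.

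As in \eqref{laplace}, the joint Laplace transform is the product of the factors $\E_\mu e^{H_N(T_i,\varphi_i)}$, which tend to $1$, and of $\det(I+\sT\sC')$, where $\sT$ is block diagonal. By Lemma \ref{lem:T}, the traces of all powers of $\sT\sC'$ converge to those of $-(1-e^{-\varphi})\cK^{\rm ext}$. The matrix $\sT\sC'$ is supported on $O(N^{1/3})$ rows and has entries $O(N^{-1/3})$, so Hadamard's inequality dominates its Fredholm series. The Laplace transform therefore converges to
\[
\det\big(I-(1-e^{-\varphi})\cK^{\rm ext}\big)=\E\exp\Big(-\sum_{i,j}\varphi_i\big(T_i^2-\mathcal A_j(T_i)\big)\Big)
\]
for all real $\varphi_i\in C_c^\infty$. This proves (b). \qed

\appendix
\section{On slowly varying perturbations along a path}

We conjugate all matrices by $e^{B_*\cdot x}$ and write $\psi=\psi(0)$, $\psi^*=\psi^*(0)$. By \eqref{Gdecay}, the entries of $G$ along $\alpha_T$ then decay exponentially. Let $\Delta(z)$ be the change in $K$ when each weight on $\alpha_T$ is multiplied by $e^{\pm z\varphi(Y_e)}$, with the sign of the flux.

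\begin{lemma}\label{lem:T}
The following holds for large $N$, locally uniformly in $z\in\mathbb C$. The matrix $\sT(z)=\Delta(I+G\Delta)^{-1}$ exists, and its entries are bounded by $Ce^{-c|x_b-x_w|}$. For continuous $\vartheta$,
\[
N^{-1/3}\sum_{w,b}\vartheta(Y_w)\,\psi_w^*\,\sT(w,b)\,\psi_b\to\int\vartheta\,(1-e^{-z\varphi})\,dY .
\]
Moreover, $\E_\mu e^{zH_N(T,\varphi)}\to1$.
\end{lemma}
\begin{proof}
First replace $z\varphi$ by a constant $c$. Let $\chi$ be the indicator of the left side of $\alpha_T$, which is the side of increasing $t$. Then $K+\Delta=e^{-c\chi}Ke^{c\chi}$ has the inverse $G_c=e^{-c\chi}Ge^{c\chi}$. So $(I+G\Delta)^{-1}=I-G_c\Delta$ exists, with exponentially decaying entries along the path.

Before conjugation, $\chi\psi$ is $O(e^{B\cdot x})$ for $B=B_*+(0,\eta)\in O$. Hence $GK\chi\psi=\chi\psi$. The function $\psi_c=e^{-c\chi}\psi$ satisfies $\Delta\psi_c=-K\psi_c=(1-e^{-c})K\chi\psi$, so $(I+G\Delta)\psi_c=\psi$. Therefore
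\[
\sT\psi=\Delta\psi_c=(1-e^{-c})K_{\alpha_T}\psi .
\]
The sum of $\psi^*\sT\psi$ over one period is thus $(1-e^{-c})\lambda_1'(0)=(1-e^{-c})\,y(e_1)$.

Return to the slowly varying function $z\varphi$. Freezing its value in each column gives an approximate inverse of $I+G\Delta$, with error $O(N^{-1/3})$ in an exponentially weighted norm. A Neumann series then gives the first two assertions.

For the last assertion, $\partial_z\log\E_\mu e^{zH_N}$ is the flux of $\varphi(Y_e)$ times the change in the probability of $e$ caused by $\Delta$. This change vanishes when $\varphi$ is constant, since $\Delta$ is then a conjugation. Taking the Neumann series one order further, the change equals $N^{-1/3}z\varphi'(Y_e)\,c_e(z\varphi(Y_e))+O(N^{-2/3})$, with $c_e$ analytic and periodic in $e$. The flux therefore converges to an integral of the form $\int z\varphi\varphi'\,c(z\varphi)\,dY$. This integral is zero, because the integrand is the derivative of a compactly supported function.
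\end{proof}

\end{document}
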